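\documentclass{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Optimal Bounds for Approximating Independent Sets in Bounded-Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An independent set in a graph is a set of pairwise nonadjacent vertices. In graphs of maximum degree $\Delta$, it is known to be hard to approximate the largest such set within a factor $o(\Delta/\log^2\Delta)$. In this paper we give a randomized algorithm that attains the factor $O(\Delta/\log^2\Delta)$, also for weighted graphs, in time polynomial in the size of the graph for all $\Delta$. This determines the approximability of the problem up to a constant factor. The algorithm rounds the Lov\'asz theta function, and we show that the worst-case integrality gap of this relaxation is $\Theta(\Delta/\log^2\Delta)$. The main step is a lower bound on the independence number of vector-colorable graphs. It is obtained by repeatedly ordering the vertices at random and tracking the entropy of a slowly changing vertex set.
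\end{abstract}

\section{Introduction}
Finding a large independent set in a sparse graph is one of the basic problems of combinatorial optimization. Let $G=(V,E)$ be a graph with $n$ vertices, maximum degree at most $\Delta$, and nonnegative vertex weights $w$. Denote by $\alpha(G,w)$ the largest weight of an independent set. We ask how well $\alpha(G,w)$ can be approximated in polynomial time, as a function of $\Delta$. The standard tool for this question is the following semidefinite relaxation \cite{Lov79,GLS88}.

\vspace*{.05in}
\noindent{\sc Definition:} The \emph{theta function} $\vartheta(G,w)$ is the maximum of $\sum_v w_vp_v$ over a unit vector $y_0$ and vectors $y_v$, $v\in V$, such that
\begin{equation}\label{eq:sdp}
p_v=\|y_v\|^2=\ip{y_0}{y_v},\qquad \ip{y_u}{y_v}=0\ \ (uv\in E).
\end{equation}

We have $\alpha(G,w)\le\vartheta(G,w)$, and the ratio of the two is called the \emph{integrality gap}. In this paper we show that the largest integrality gap and the best approximation factor are both of order $\Delta/\log^2\Delta$.

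The last step of our algorithm uses a simple case of the argument by which Tamo, Barg, and Frolov bound the rate of locally recoverable codes \cite[Lemma III.1]{TBF16}. They order the coordinates at random and select those that outrank all members of one of their recovering sets. If the only recovering set of a vertex is its neighborhood, this is the rule of Caro and Wei (see \cite{AS16}), and it yields an independent set of expected weight at least $w(V)/(\Delta+1)$.

Our main step differs from this argument in two ways. First, the order is drawn from a solution of \eqref{eq:sdp}, so that adjacent vertices tend to land in opposite halves of it. Second, we use many independent orders, and each of them has only a slight effect. We maintain a vertex set that is allowed to contain edges. In each round, vertices of the upper half may join the set and vertices of the lower half may leave it. We show that a round gains enough free energy to pay for a stiffer penalty on the edges. In the end few edges are left, while the set still has large entropy and must therefore be large.

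A note on conventions: unit weights are omitted from the notation, and $c$ denotes positive absolute constants. As is customary, algorithms are described in exact real arithmetic. This is harmless, since a solution of \eqref{eq:sdp} of value $\vartheta/2$ is sufficient, and each of our polynomially many random choices can be sampled with an arbitrarily small inverse-polynomial error.

\section{An overview of bounds for independent sets}
Below $\tilde O$ hides powers of $\log\log\Delta$.

\subsection{Known results, Algorithms and hardness}
The best approximation factor that we know of with running time polynomial in both $n$ and $\Delta$ is
\begin{equation}\label{eq:old}
O\Big(\frac{\Delta\log\log\Delta}{\log\Delta}\Big),
\end{equation}
see \cite{Hal00,Hal02}. It rests on the rounding method of Karger, Motwani, and Sudan \cite{KMS98} and of Alon and Kahale \cite{AK98}. Bansal, Gupta, and Guruganesh \cite{BGG18}, building on \cite{Ban15}, obtained the factor $\tilde O(\Delta/\log^2\Delta)$ in time $2^{O(\Delta)}\mathrm{poly}(n)$ by using a hierarchy of stronger relaxations.

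In the other direction, Austrin, Khot, and Safra \cite{AKS11} proved hardness of approximation within $c\Delta/\log^2\Delta$ under the Unique Games Conjecture. Bhangale and Khot \cite{BK19} removed this assumption. We use their result in the following form: there is $c>0$ such that, for every large constant $\Delta$, no randomized polynomial-time algorithm approximates $\alpha(G)$ within $c\Delta/\log^2\Delta$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\subsection{Known results, The integrality gap}
The work closest to ours is \cite{BGG18}, where the integrality gap of $\vartheta$ is shown to be
\begin{equation}\label{eq:oldgap}
\tilde O\big(\Delta/\log^{3/2}\Delta\big).
\end{equation}
The proof is nonconstructive and goes through a bound for $K_r$-free graphs, the critical case being $r\approx\log\Delta$. The results of \cite{Ban15,BGG18} for stronger relaxations go through graphs with $r$-colorable neighborhoods. For these, Alon's bound \cite{Alo96} loses a factor $\log r$, which is of order $\log\log\Delta$ in the critical case. It was recently proved in \cite{OAI26} that $K_r$-free graphs of average degree $d$ have independent sets of size $c_rn\log d/d$. That theorem is stated for fixed $r$, and we do not use it.

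Three questions are left open by these results: whether the exponent $3/2$ in \eqref{eq:oldgap} can be raised to $2$, whether the exponential dependence of the running time on $\Delta$ can be avoided, and whether the factors $\log\log\Delta$ are necessary.

\subsection{New bounds}
The following theorem answers all three questions.

\vspace{3mm}\noindent{\bf Theorem A}. {\em There is a randomized polynomial-time algorithm that, given a weighted graph of maximum degree at most $\Delta\ge2$, finds an independent set $I$ with
\begin{equation}\label{eq:A}
\E\,w(I)\ge c\,\frac{\ln^2\Delta}{\Delta}\,\vartheta(G,w).
\end{equation}
The polynomial and the constant $c$ do not depend on $\Delta$.}

\vspace{2mm}\noindent{\sc Remarks:}

\noindent 1. The theorem improves \eqref{eq:old} by a factor $\log\Delta\,\log\log\Delta$, and \eqref{eq:oldgap} by a factor of at least $\sqrt{\log\Delta}$.

\noindent 2. Since $w(I)\le\vartheta(G,w)$ always, the best of polynomially many runs attains half of the bound \eqref{eq:A} with high probability.

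\vspace{2mm}
Call a family of unit vectors $z_v$ a \emph{$\rho$-coloring} of $G$ if $\ip{z_u}{z_v}\le-\rho$ for every edge $uv$. In the terminology of \cite{KMS98} this is a vector $(1+1/\rho)$-coloring. Put
$$\beta(s)=\ln\max(2,64/s).$$

\vspace{1mm}\noindent{\bf Theorem B}. {\em Let $d$ be sufficiently large, let $L=\ln d$, and let $d^{-1/2}\le\rho\le1/4$. Given a graph with $n$ vertices and average degree at most $d$, together with a $\rho$-coloring, one can find in randomized time $\mathrm{poly}(n,d)$ an independent set $I$ with
\begin{equation}\label{eq:B}
\E|I|\ge\frac{e^{\rho L/2}}{32\,\beta(\rho L)}\cdot\frac{nL}{d}.
\end{equation}}

In particular, vector chromatic number $O(\log d)$ already forces an independent set of size $cn\log d/d$, as in a triangle-free graph.

\vspace{3mm}\noindent{\bf Theorem C}. {\em For every sufficiently large $\Delta$ there is a graph $G$ of maximum degree at most $\Delta$ with
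$$\vartheta(G)\ge\frac{\Delta}{4000\ln^2\Delta}\,\alpha(G).$$}

Theorem C follows the constructions of \cite{FLS04,AKS11}. We include its short proof so that the optimality of \eqref{eq:A} rests on no complexity assumption. Combining Theorems A and C with \cite{BK19}, we obtain the following statement.

\vspace{3mm}\noindent{\bf Corollary}. {\em On graphs of maximum degree $\Delta$, the largest integrality gap of $\vartheta$ is $\Theta(\Delta/\log^2\Delta)$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the best approximation factor attainable in randomized polynomial time is of the same order.}

\section{An Upper Bound on the Integrality Gap}
In this section we derive Theorem A from Theorem B.

\subsection{Orderings, level sets, and weights}
Given $S\subseteq V$, let $e(S)$ be the number of edges inside $S$. We begin with the selection rule mentioned in the Introduction.

\begin{lemma}\label{lem:order}
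Order $S$ uniformly at random, and let $I$ consist of the vertices that outrank all their neighbors in $S$. Then $I$ is independent, $|I|\ge|S|-e(S)$, and $\E\,w(I)\ge w(S)/(\Delta+1)$.
\end{lemma}
\begin{IEEEproof}
A vertex is rejected exactly when it is the lower end of some edge inside $S$, which gives the first two claims. A vertex with $k$ neighbors in $S$ is kept with probability $1/(k+1)$.
\end{IEEEproof}

The next observation is standard; see \cite{AK98,Hal02}.

\begin{lemma}\label{lem:level}
Given a solution of \eqref{eq:sdp} and $\rho>0$, one can compute a $\rho$-coloring of the subgraph induced by $U=\{v:p_v\ge\rho\}$.
\end{lemma}
\begin{IEEEproof}
Put $y'_v=y_v-p_vy_0$. Then $\|y'_v\|^2=p_v(1-p_v)$, and $\ip{y'_u}{y'_v}=-p_up_v$ for every edge $uv$. If $p_v=1$, then $y_v'=0$, so $v$ has no neighbor in $U$ and $z_v$ can be any unit vector. For the other $v\in U$ put $z_v=y'_v/\|y'_v\|$. On the edges inside $U$ we get $\ip{z_u}{z_v}\le-\sqrt{p_up_v}\le-\rho$.
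\end{IEEEproof}

\begin{lemma}\label{lem:weights}
Let $d=2\Delta$, $L$, and $\rho$ be as in Theorem B. Given a $\rho$-coloring of the subgraph induced by $U\subseteq V$, one can find an independent set $I\subseteq U$ with
$$\E\,w(I)\ge\frac{e^{\rho L/2}}{128\,\beta(\rho L)}\cdot\frac{w(U)L}{d}.$$
\end{lemma}
\begin{IEEEproof}
We may assume that $w(U)>0$. Scale the weights so that the largest weight in $U$ is $2|U|$. Discard the vertices of weight less than $1$, and round every other weight down to a power of two, $m_v$. Then $w(U)/4\le\sum_v m_v\le2|U|^2$.

Form a graph $H$ on the pairs $(v,i)$, $0\le i<m_v$. Join $(u,i)$ to $(v,j)$ if $uv\in E$ and $i\equiv j$ modulo $\min(m_u,m_v)$. An edge $uv$ gives rise to $\max(m_u,m_v)\le m_u+m_v$ edges of $H$, so the average degree of $H$ is at most $2\Delta$. Assigning $z_v$ to every $(v,i)$ gives a $\rho$-coloring of $H$.

Let $J$ be the independent set of $H$ found by Theorem B. Choose $r$ uniformly modulo $\max_v m_v$, and put $I=\{v:(v,r\bmod m_v)\in J\}$. This set is independent in $G$. Each pair $(v,i)\in J$ places $v$ in $I$ with probability $1/m_v$, and these events are disjoint for different $i$. Hence $\E\,w(I)\ge\E|J|$, and the claim follows from \eqref{eq:B}.
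\end{IEEEproof}

\subsection{Proof of the bound \eqref{eq:A}}
For bounded $\Delta$ the claim follows from Lemma \ref{lem:order}, since $\vartheta(G,w)\le w(V)$. Let $\Delta$ be large. We may assume that $\Delta\le n$, because for $\Delta>n$ the bound \eqref{eq:A} follows, up to the constant, from the case $\Delta=n$. Put $d=2\Delta$ and $L=\ln d$.

Solve \eqref{eq:sdp}. For all $j\ge2$ such that $\rho_j:=2^{-j}\ge d^{-1/2}$, let $U_j=\{v:p_v\ge\rho_j\}$. Apply Lemma \ref{lem:order} to $V$ and Lemmas \ref{lem:level} and \ref{lem:weights} to every $U_j$. Output the heaviest of the sets obtained, and let $W$ be its expected weight.

A vertex that lies in no $U_j$ has $p_v<2d^{-1/2}$. Any other vertex has $p_v\le4\rho_j$, where $U_j$ is the first set containing it. Writing $s_j=\rho_jL$, we obtain
\begin{align*}
\vartheta(G,w)&\le2d^{-1/2}w(V)+4\sum_j\rho_j\,w(U_j)\\
&\le2\sqrt d\,W+\frac{512\,d\,W}{L^2}\sum_js_j\,\beta(s_j)\,e^{-s_j/2}.
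\end{align*}
The numbers $s_j$ form a geometric progression with ratio $1/2$. The summand is $O(\sqrt{s_j})$ for $s_j\le1$ and $O(1/s_j)$ for $s_j\ge1$, so the sum is bounded by an absolute constant. Thus $\vartheta(G,w)=O(Wd/L^2)$, which is \eqref{eq:A}.

\section{Independent Sets in Vector-Colorable Graphs}
Here we prove Theorem B. As in \cite{She95,Alo96}, the size of the set will be deduced from its entropy. Measuring the progress of a birth-and-death chain by its free energy is also a classical idea \cite{Hol71}. The new ingredient is Lemma \ref{lem:round}. Throughout this section $M=\max(n,d)$.

\subsection{Gaussian orderings}
Let $g$ be a standard Gaussian vector, and order the vertices by the scores $g_v=\ip g{z_v}$. We use the top of this order as in \cite{KMS98}, and its two halves as in \cite{GW95}. Let $\sigma_v\in\{\pm1\}$ be the sign of $g_v$, and let $Q(\theta)$ be the probability that a standard normal variable is at least $\theta$.

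\begin{lemma}\label{lem:gauss}
The vectors $\sigma$ and $-\sigma$ have the same law. For every edge $uv$ and every $\theta>0$,
\begin{gather}
\E\,\sigma_u\sigma_v\le-\rho/2,\label{eq:sign}\\
\Pr(g_u\ge\theta,\ g_v\ge\theta)\le Q(\theta)^2e^{-\rho\theta^2}.\label{eq:cap}
\end{gather}
\end{lemma}
\begin{IEEEproof}
The first claim is clear. Let $\ip{z_u}{z_v}=-r$, where $r\ge\rho$. Then $\E\,\sigma_u\sigma_v=-\frac2\pi\arcsin r\le-\rho/2$.

Write $g_v=-rg_u+\sqrt{1-r^2}\,\xi$, where $\xi$ is standard normal and independent of $g_u$. The event in \eqref{eq:cap} implies that $g_u\ge\theta$ and $\xi\ge\theta+\rho\theta$. Shifting the variable of integration gives $Q(\theta+\delta)\le e^{-\theta\delta}Q(\theta)$ for $\delta\ge0$, and \eqref{eq:cap} follows.
\end{IEEEproof}

\subsection{The effect of one ordering}
For $S\subseteq V$, let $x_v=x_v(S)$ be the indicator of $v\in S$, and let $N_v=N_v(S)$ be the number of neighbors of $v$ in $S$. Fix parameters
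\begin{equation}\label{eq:range}
0<\lambda\le1,\qquad 1/M\le\gamma\le1/2 .
\end{equation}
The \emph{free energy} of a probability distribution $\mu$ on the subsets of $V$ is
\begin{align*}
F_{\lambda,\gamma}(\mu)&=\sum_S\mu(S)\ln\frac{\lambda^{|S|}\gamma^{e(S)}}{\mu(S)}\\
&=H(\mu)+(\ln\lambda)\,\E_\mu|S|+(\ln\gamma)\,\E_\mu e(S),
\end{align*}
where $H$ is the entropy in nats. Put
$$a_v=a_v(S)=(1-x_v)\,\lambda\gamma^{N_v}.$$

A sign vector $\sigma$ defines a continuous-time Markov chain on the subsets of $V$:
\begin{itemize}
\item a vertex $v\notin S$ with $\sigma_v=+1$ joins $S$ at rate $a_v(S)$;
\item a vertex $v\in S$ with $\sigma_v=-1$ leaves $S$ at rate $1$.
\end{itemize}
Every vertex moves at most once, so the chain is easy to simulate. Denote by $\mu^\sigma_t$ its law at time $t$ when it is started from $\mu$.

\begin{lemma}\label{lem:round}
Let $\kappa=\rho/(8\gamma)$ and $0<\tau\le M^{-2}$, and let $\sigma$ come from a Gaussian ordering. For every distribution $\mu$,
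\begin{multline}\label{eq:round}
\E_\sigma F_{\lambda,\gamma}(\mu^\sigma_\tau)\ge F_{\lambda,\gamma}(\mu)\\
+\tau^2\,\E_\mu\big[\kappa\,e(S)-|S|\big]-\tau^3M^5 .
\end{multline}
\end{lemma}
\begin{IEEEproof}
Both sides are continuous in $\mu$, so we may assume that $\mu$ is strictly positive. Then so is $\mu^\sigma_t$. Fix $\sigma$ for the moment, and write $\mu_t=\mu_t^\sigma$, $F(t)=F_{\lambda,\gamma}(\mu_t)$, and $\E_t$ for the expectation under $\mu_t$.

\emph{The derivative of the free energy.} For a pair $(S,v)$ with $v\notin S$ put
$$A=\mu_t(S)\,a_v(S),\qquad B=\mu_t(S\cup\{v\}).$$
The flow of probability from $S$ to $S\cup\{v\}$ equals $A$ if $\sigma_v=+1$ and $-B$ if $\sigma_v=-1$. When $v$ is added to $S$, the quantity $\ln(\lambda^{|S|}\gamma^{e(S)}/\mu_t(S))$ increases by $\ln(A/B)$. Therefore $F'(t)$ is a sum over the pairs $(S,v)$, with the term $A\ln(A/B)$ if $\sigma_v=+1$ and the term $B\ln(B/A)$ if $\sigma_v=-1$.

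For all real $\phi$ we have $A\ln(A/B)\ge A(1+\phi)-Be^\phi$, and for $|\phi|\le1$ we have $e^\phi\le1+\phi+\phi^2$. If $\sigma_v=-1$, use these inequalities with $A$ and $B$ interchanged and with $-\phi$ in place of $\phi$. In both cases the term of $(S,v)$ is at least
\begin{equation}\label{eq:term}
(A-B)(\sigma_v+\phi)-(A+B)\phi^2 .
\end{equation}

We take $\phi=t\psi_v(S)$, where $\psi_v=1-\kappa N_v$. By \eqref{eq:range} we have $|\psi_v|\le M^2$, so $|\phi|\le1$ for $t\le\tau$. The function $\psi_v$ does not depend on $x_v$. Hence, for fixed $v$, the sum of $(A-B)(\sigma_v+\phi)$ over $S$ equals $\E_t[(a_v-x_v)(\sigma_v+t\psi_v)]$. The sum of $A+B$ equals $\E_t[a_v+x_v]\le1$. Defining
$$R=\sum_v\sigma_v(a_v-x_v),\qquad\Psi=\sum_v\psi_v(a_v-x_v),$$
we obtain from \eqref{eq:term}
\begin{equation}\label{eq:der}
F'(t)\ge\E_tR+t\,\E_t\Psi-t^2M^5 .
\end{equation}

\emph{Expansion at $t=0$.} Let $\cL$ be the generator of the chain, so that $\frac{d}{dt}\E_tf=\E_t\cL f$. All rates are at most $1$, and thus $\|\cL f\|_\infty\le2M\|f\|_\infty$ for every function $f$. Since $\|R\|_\infty\le M$ and $\|\Psi\|_\infty\le M^3$, Taylor's formula gives
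\begin{align*}
\E_tR&\ge\E_\mu R+t\,\E_\mu\cL R-2t^2M^3,\\
\E_t\Psi&\ge\E_\mu\Psi-2tM^4 .
\end{align*}
Substituting this into \eqref{eq:der} and using $M\ge2$, we get
\begin{equation}\label{eq:der2}
F'(t)\ge\E_\mu R+t\,\E_\mu[\cL R+\Psi]-3t^2M^5 .
\end{equation}

\emph{Averaging over the ordering.} By symmetry $\E_\sigma R=0$. Let us compute $\cL R$. When $v$ moves, in either direction, its own term in $R$ decreases by $1+\lambda\gamma^{N_v}\le2$. For each neighbor $u$ of $v$, the value $a_u$ is multiplied by $\gamma$ if $v$ joins and by $1/\gamma$ if $v$ leaves. Consequently
\begin{align*}
\cL R\ge&-\sum_{v:\,\sigma_v=+1}a_v\Big(2+(1-\gamma)\sum_{u\sim v}\sigma_u\sigma_va_u\Big)\\
&-\sum_{v:\,\sigma_v=-1}x_v\Big(2+\frac{1-\gamma}{\gamma}\sum_{u\sim v}\sigma_u\sigma_va_u\Big).
\end{align*}
Each value of $\sigma_v$ has probability $1/2$. By symmetry and \eqref{eq:sign}, for an edge $uv$ and either $\epsilon=\pm1$,
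$$\E_\sigma\big[\sigma_u\sigma_v\mathbf 1(\sigma_v=\epsilon)\big]=\tfrac12\,\E_\sigma\sigma_u\sigma_v\le-\rho/4 .$$
The products $a_ua_v$ therefore receive nonnegative coefficients and can be dropped. The products $a_ux_v$ receive coefficients of at least $\rho(1-\gamma)/(4\gamma)\ge\kappa$. Thus, for every set $S$,
$$\E_\sigma\cL R\ge\sum_u\big(-a_u-x_u+\kappa N_ua_u\big).$$
Adding $\Psi=\sum_u(1-\kappa N_u)(a_u-x_u)$ cancels every term that contains $a_u$. We are left with
$$\E_\sigma\cL R+\Psi\ge\sum_u(\kappa N_u-2)x_u=2\kappa\,e(S)-2|S| .$$
Now average \eqref{eq:der2} over $\sigma$ and integrate from $0$ to $\tau$.
\end{IEEEproof}

\vspace*{.05in}
{\em Remark:} The lemma makes no assumption that $\mu$ is close to the Gibbs distribution $\mu(S)\propto\lambda^{|S|}\gamma^{e(S)}$. This is why no bound on a mixing time is needed below.

\subsection{The algorithm}
Define the following parameters:
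\begin{gather*}
\beta=\beta(\rho L),\qquad\Gamma=e^{\rho L/2},\qquad\theta=\sqrt{L/2},\\
P=Q(\theta),\qquad q=\frac{L\Gamma}{4\beta dP},\qquad T=\lceil M\rceil^{15},\\
\gamma_0=e^{-\beta}=\min\Big(\frac12,\frac{\rho L}{64}\Big),\qquad\tau^2=\frac{8(\gamma_0-1/d)}{\rho T},\\
\lambda_j=d^{-1/8}e^{j\tau^2},\qquad\gamma_j=\gamma_0-\frac{j\rho\tau^2}{8}\qquad(0\le j\le T).
\end{gather*}

Let us record their properties for large $d$. Since $\rho\ge d^{-1/2}$, we have $\gamma_0>1/d$, and so $\ln2\le\beta\le L$. Next, $P\ge d^{-1/3}$ and $\Gamma\le d^{1/8}$, which gives $q\le d^{-1/2}$. Finally, $\gamma_T=1/d$ and $T\tau^2\le L/8$, so every pair $(\lambda_j,\gamma_j)$ satisfies \eqref{eq:range}. The last inequality also gives $\tau\le M^{-7}$ and
\begin{equation}\label{eq:err}
T\tau^3M^5\le1/M\le n/d .
\end{equation}

The algorithm has three steps.
\begin{enumerate}
\item Draw a Gaussian ordering. Put each vertex with $g_v\ge\theta$ into $S$, independently with probability $q$.
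\item For $j=1,\dots,T$, draw a new Gaussian ordering with sign vector $\sigma$. Run the chain defined by $\sigma,\lambda_j,\gamma_j$ from the current set $S$ for time $\tau$.
\item Apply Lemma \ref{lem:order} to the final set $S$, and output the resulting independent set $I$.
\end{enumerate}
Its running time is polynomial in $M$. The entropy is used only in the analysis and is never computed.

\subsection{Proof of the bound \eqref{eq:B}}
Let $\mu_j$ be the law of $S$ after round $j$, conditional on all the Gaussian vectors drawn up to that point. Write $F_j=F_{\lambda_j,\gamma_j}$.

\emph{The initial free energy.} Put $p=Pq=L\Gamma/(4\beta d)$. Each vertex with $g_v\ge\theta$ contributes at least $q\ln(1/q)\ge qL/2$ to $H(\mu_0)$. There are at most $nd/2$ edges, and by \eqref{eq:cap} each of them lies inside $S$ with probability at most $p^2/\Gamma$. Hence
\begin{equation}\label{eq:init}
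\E F_0(\mu_0)\ge np\Big(\frac L2-\frac L8-\frac{\beta pd}{2\Gamma}\Big)=\frac{npL}4=\frac{nL^2\Gamma}{16\beta d}.
\end{equation}

\emph{One round.} Put $\kappa_j=\rho/(8\gamma_j)$. We have
$$\ln\frac{\gamma_{j-1}}{\gamma_j}\le\frac{\gamma_{j-1}-\gamma_j}{\gamma_j}=\tau^2\kappa_j,\qquad\ln\frac{\lambda_j}{\lambda_{j-1}}=\tau^2 .$$
Therefore the change of parameters satisfies
$$F_j(\mu_{j-1})\ge F_{j-1}(\mu_{j-1})-\tau^2\,\E_{\mu_{j-1}}\big[\kappa_je(S)-|S|\big].$$
The subtracted term is exactly the gain in \eqref{eq:round}. The ordering of round $j$ is independent of the past, so Lemma \ref{lem:round} gives
$$\E F_j(\mu_j)\ge\E F_{j-1}(\mu_{j-1})-\tau^3M^5 .$$
Summing over $j$ and using \eqref{eq:err}, we obtain
\begin{equation}\label{eq:mono}
\E F_T(\mu_T)\ge\E F_0(\mu_0)-n/d .
\end{equation}

\emph{From entropy to size.} The relative entropy of any $\mu$ with respect to the distribution proportional to $d^{-|S|}$ is nonnegative. This means that
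$$H(\mu)\le L\,\E_\mu|S|+n\ln(1+1/d)\le L\,\E_\mu|S|+n/d .$$
Since $\lambda_T\le1$ and $\ln\gamma_T=-L$, it follows that
$$F_T(\mu_T)\le L\,\E_{\mu_T}\big[|S|-e(S)\big]+n/d .$$
Combining this with Lemma \ref{lem:order}, \eqref{eq:init}, and \eqref{eq:mono}, we get
$$L\,\E|I|\ge\frac{nL^2\Gamma}{16\beta d}-\frac{2n}d\ge\frac{nL^2\Gamma}{32\beta d}.$$
The last step uses $\beta\le L$, $\Gamma\ge1$, and $L\ge64$. This proves Theorem B, and with it Theorem A.

\section{A Lower Bound on the Integrality Gap}
Here we prove Theorem C. In this section $L=\ln\Delta$ and $\rho=1/L\le1/2$. Let $n=2^D$, where $D$ is large in terms of $\Delta$.

Let $(x,y)$ be a random pair of points of $\{\pm1\}^D$ such that the pairs $(x_i,y_i)$ are independent, with $\E x_i=\E y_i=0$ and $\E x_iy_i=-\rho$. The reverse hypercontractive inequality of \cite{MORSS06}, applied to the sets $A$ and $-A$, states that every $A\subseteq\{\pm1\}^D$ of density $\nu$ satisfies
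$$\Pr(x\in A,\ y\in A)\ge\nu^{2/(1-\rho)}.$$
For $\nu\ge1/\Delta$ the right-hand side is at least $e^{-4}\nu^2$.

Sample $m=\lfloor\Delta n/8\rfloor$ such pairs independently, and put $k=\lceil1000nL/\Delta\rceil$. A fixed set of size $k$ contains none of the pairs with probability at most
$$\exp(-me^{-4}k^2/n^2)\le e^{-2kL}.$$
There are at most $(en/k)^k\le e^{kL}$ such sets. Hence, with probability tending to one as $D\to\infty$, every set of size $k$ contains a sampled pair.

Call a pair \emph{bad} if $|\ip xy/D+\rho|>\rho/\Delta$. In particular, a pair with $x=y$ is bad. By the law of large numbers the expected number of bad pairs is $o(n)$. We can therefore fix an outcome in which there are at most $n/8$ bad pairs and every set of size $k$ contains a sampled pair.

Delete the ends of the bad pairs, and also the at most $2m/\Delta\le n/4$ points that lie in more than $\Delta$ pairs. The pairs among the remaining points form a graph $G$ with at least $n/2$ vertices, maximum degree at most $\Delta$, and
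\begin{equation}\label{eq:alpha}
\alpha(G)\le1000nL/\Delta .
\end{equation}

Let $Z$ be the positive semidefinite matrix with entries $\ip xy/D$, indexed by the vertices of $G$. Replace the entries that correspond to edges by $-\rho$. This changes each row by at most $\rho$ in the $\ell_1$ norm. Adding $\rho$ to the diagonal therefore gives a positive semidefinite matrix $Z'$, with $1+\rho$ on the diagonal and $-\rho$ on the edges.

Put $p=\rho/(1+2\rho)$, and take vectors $y'_v$ orthogonal to $y_0$ with Gram matrix $(p^2/\rho)Z'$. Then $\|y'_v\|^2=p(1-p)$, and $\ip{y'_u}{y'_v}=-p^2$ on the edges. Hence the vectors $y_v=py_0+y'_v$ satisfy \eqref{eq:sdp} with $p_v=p$. It follows that $\vartheta(G)\ge np/2\ge n/(4L)$, and comparison with \eqref{eq:alpha} completes the proof.

\section{Concluding remarks}
We have made no attempt to optimize the constant in \eqref{eq:A} or the running time, which is a polynomial of high degree. The leading constant of the integrality gap remains unknown. The algorithm depends on randomness in an essential way, since its potential function is an entropy, and it would be interesting to attain the same factor deterministically.

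Lemma \ref{lem:round} uses only a symmetric random bipartition that cuts every edge with probability somewhat above $1/2$. It may therefore apply to other packing problems in which such bipartitions are available. Another natural question is whether every graph of maximum degree $\Delta$ and vector chromatic number $O(\log\Delta)$ can be colored with $O(\Delta/\log\Delta)$ colors. By linear programming duality, Lemma \ref{lem:weights} gives this bound for the fractional chromatic number.

\begin{thebibliography}{99}
\bibitem{Alo96} N. Alon, ``Independence numbers of locally sparse graphs and a Ramsey type problem,'' \emph{Random Structures Algorithms}, vol. 9, 1996.
\bibitem{AK98} N. Alon and N. Kahale, ``Approximating the independence number via the $\vartheta$-function,'' \emph{Math. Programming}, vol. 80, 1998.
\bibitem{AS16} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th ed. Wiley, 2016.
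\bibitem{AKS11} P. Austrin, S. Khot, and M. Safra, ``Inapproximability of vertex cover and independent set in bounded degree graphs,'' \emph{Theory of Computing}, vol. 7, 2011.
\bibitem{Ban15} N. Bansal, ``Approximating independent sets in sparse graphs,'' in \emph{Proc. SODA}, 2015.
\bibitem{BGG18} N. Bansal, A. Gupta, and G. Guruganesh, ``On the Lov\'asz theta function for independent sets in sparse graphs,'' \emph{SIAM J. Comput.}, vol. 47, 2018.
\bibitem{BK19} A. Bhangale and S. Khot, ``UG-hardness to NP-hardness by losing half,'' in \emph{Proc. Computational Complexity Conference}, 2019.
\bibitem{FLS04} U. Feige, M. Langberg, and G. Schechtman, ``Graphs with tiny vector chromatic numbers and huge chromatic numbers,'' \emph{SIAM J. Comput.}, vol. 33, 2004.
\bibitem{GW95} M. X. Goemans and D. P. Williamson, ``Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming,'' \emph{J. ACM}, vol. 42, 1995.
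\bibitem{GLS88} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{Hal00} M. M. Halld\'orsson, ``Approximations of weighted independent set and hereditary subset problems,'' \emph{J. Graph Algorithms Appl.}, vol. 4, 2000.
\bibitem{Hal02} E. Halperin, ``Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs,'' \emph{SIAM J. Comput.}, vol. 31, 2002.
\bibitem{Hol71} R. Holley, ``Free energy in a Markovian model of a lattice spin system,'' \emph{Comm. Math. Phys.}, vol. 23, 1971.
\bibitem{KMS98} D. Karger, R. Motwani, and M. Sudan, ``Approximate graph coloring by semidefinite programming,'' \emph{J. ACM}, vol. 45, 1998.
\bibitem{Lov79} L. Lov\'asz, ``On the Shannon capacity of a graph,'' \emph{IEEE Trans. Inform. Theory}, vol. 25, 1979.
\bibitem{MORSS06} E. Mossel, R. O'Donnell, O. Regev, J. E. Steif, and B. Sudakov, ``Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality,'' \emph{Israel J. Math.}, vol. 154, 2006.
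\bibitem{OAI26} OpenAI, ``A logarithmic independence bound for clique-free graphs,'' preprint, github.com/openai/math, Sept. 2026.
\bibitem{She95} J. B. Shearer, ``On the independence number of sparse graphs,'' \emph{Random Structures Algorithms}, vol. 7, 1995.
\bibitem{TBF16} I. Tamo, A. Barg, and A. Frolov, ``Bounds on the parameters of locally recoverable codes,'' \emph{IEEE Trans. Inform. Theory}, vol. 62, 2016.
\end{thebibliography}
\end{document}
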